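\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\artanh}{\operatorname{artanh}}
\title[Isoperimetry in flat tori near half volume]{Isoperimetry in flat tori near half volume:\\ classification and quantitative stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We solve the isoperimetric problem near half volume in every flat torus of every dimension. On an interval of volume fractions around $1/2$ that depends neither on the lattice nor on the dimension, the minimizers are exactly the slabs orthogonal to the shortest vectors of the dual lattice. On the same interval we prove a stability estimate with the optimal exponent two and an absolute constant. For flat three-tori the classification holds at all volume fractions between $9/20$ and $11/20$. The results also determine the Cheeger constant and the one-parameter width of every flat torus.
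\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The periodic isoperimetric problem asks for the sets of least perimeter and given volume in a flat torus $\R^n/\Lambda$; see \cite{HPRR,Ros}. For the cubic lattice in dimension three, Deng--Li--Liu~\cite{DLL} and OpenAI~\cite{OpenAI} show that the solutions are balls, round tubes, slabs and their complements. This list is not valid for all lattices. Heller--Heller--Traizet~\cite{HHT} find better surfaces of genus two over the hexagonal lattice, and Milman~\cite{MilmanSlabs} disproves the analogous list for cubic lattices in dimensions $n\ge10$.

We show that near half volume the problem has a single answer for all lattices in all dimensions.

\subsection{Flat tori and the principal result}

Let $\Lambda\subset\R^n$ be a lattice and $T=\R^n/\Lambda$. Both the volume $|E|$ and the perimeter $\Per(E)$ of a set $E\subset T$ are divided by the covolume of $\Lambda$, so that $|T|=1$. Sets are identified modulo null sets. Put
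\[
 I(v)=\inf_{|E|=v}\Per(E),\qquad
 \Lambda^*=\{\xi\in\R^n:\xi\cdot\Lambda\subset2\pi\Z\},\qquad
 \mu=\min_{\xi\in\Lambda^*\setminus\{0\}}|\xi| .
\]
The first positive eigenvalue of $-\Delta$ on $T$ is $\mu^2$.

For primitive $\xi\in\Lambda^*$, a \emph{$\xi$-slab} is the preimage of a proper arc under $x\mapsto\xi\cdot x\in\R/2\pi\Z$. It is bounded by two parallel flat subtori and has perimeter $|\xi|/\pi$. Hence $I\le\mu/\pi$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\varepsilon_0>0$ with the following property. For every $n\ge2$, every lattice $\Lambda\subset\R^n$ and every $v$ with $|v-1/2|\le\varepsilon_0$,
\[
 I(v)=\frac\mu\pi .
\]
The minimizers of volume $v$ are exactly the $\xi$-slabs of volume $v$ with $|\xi|=\mu$.
\end{theorem}

For primitive $\xi$ and $0<|E|<1$, define
\[
 \alpha_\xi(E)=\min\{|E\triangle S|:\ S\text{ is a $\xi$-slab},\ |S|=|E|\}.
\]

\begin{theorem}\label{thm:stability}
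There is an absolute constant $c_0>0$ such that, in every flat torus of dimension $n\ge2$, every set $E$ with $\bigl||E|-1/2\bigr|\le\varepsilon_0$ satisfies
\begin{equation}\label{eq:stability}
 \Per(E)-\frac\mu\pi\ \ge\ c_0\min_{\xi\ \mathrm{primitive}}
 \bigl\{\,|\xi|-\mu+\mu\,\alpha_\xi(E)^2\bigr\}.
\end{equation}
The exponent two cannot be lowered in any such torus.
\end{theorem}

In dimension three a separate argument gives an explicit interval.

\begin{theorem}\label{thm:three}
If $n=3$, the conclusions of Theorem~\ref{thm:main} hold for every lattice and all $v\in[9/20,11/20]$.
\end{theorem}

We do not compute $\varepsilon_0$, and the interval in Theorem~\ref{thm:three} is not optimal. In the hexagonal two-torus, disks beat slabs for $v<2/(\sqrt3\,\pi)=0.3675\ldots$, so no universal interval extends below this value. Whether it is the exact threshold remains open. We also leave open the maximal interval for the cube in dimensions $n\ge4$.

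\subsection{Consequences for widths and minimal hypersurfaces}

\begin{corollary}\label{cor:consequences}
The following statements hold in every flat torus of dimension $n\ge2$.
\begin{enumerate}
\item The Cheeger constant $\inf_{0<|E|\le1/2}\Per(E)/|E|$ equals $2\mu/\pi$.
\item The infimum of $\sup_t\Per(E_t)$ over all $L^1$-continuous paths from $\varnothing$ to $T$ equals $\mu/\pi$.
\item If $\partial E$ is a nonempty smooth minimal hypersurface, then $\Per(E)\ge\mu/\pi$. Equality holds only for $\xi$-slabs with $|\xi|=\mu$.
\end{enumerate}
\end{corollary}

\subsection{Earlier results and the remaining obstruction}

Flat two-tori are treated in \cite{HHM}. For cubic lattices, Hadwiger~\cite{Hadwiger} proved that slabs minimize at half volume, and Barthe--Maurey~\cite{BM} derived this from Gaussian isoperimetry. Acerbi--Fusco--Morini~\cite{AFM} and Glaudo~\cite{Glaudo} extended it to an interval depending on the dimension. Glaudo asked for an interval independent of the dimension; see also Brezis~\cite[Open Problem 10.1]{Brezis}. Yu~\cite{Yu} obtains explicit such intervals for powers of the segment and of the circle, which is the closest predecessor of Theorem~\ref{thm:main}. In the three-dimensional cube the maximal interval is $[1/\pi,1-1/\pi]$ \cite{DLL,OpenAI}.

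For an arbitrary lattice, the inequality of Buser~\cite{Buser}, in the dimension-free form of Ledoux~\cite{Ledoux}, determines $I(1/2)$ up to an absolute factor. Milman~\cite{MilmanTori} gives a new proof of Hadwiger's lower bound for general lattices; that bound is sharp for $\Z^n$. We know of no published determination of the minimizers for general lattices, even for $n=3$ and $v=1/2$.

The exact results above for $n\ge3$ use the orthogonal product structure, through reflections, coordinate compressions or tensorization. None of these is available for a general lattice. Induction by slicing also loses a factor, because the fibres of a shortest $\xi$ can have spectral gap $3\mu^2/4$. Finally, $\Lambda^*$ can have exponentially many vectors of length close to $\mu$, and all of them give competing slabs.

\subsection{Reduction to the spectral gap}

The parallel sets of a minimizer have perimeter bounded by an affine function of their volume. We use the volume of these sets as a coordinate $\theta:T\to[0,1]$ and test the Poincar\'e inequality with functions of $\theta$. The strategy goes back to Heintze--Karcher~\cite{HK}, Gromov and Buser~\cite{Buser}, and Milman~\cite{MilmanConc} used it to pass from concentration to isoperimetry. We derive the perimeter bound from translations and submodularity, so that it also applies to penalized minimizers. Near half volume it shows that $\cos\pi\theta$ is almost a first eigenfunction and almost solves $|\nabla f|^2=\mu^2(1-f^2)$.

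\subsection{Exclusion of several frequencies}

The main step, Proposition~\ref{prop:rigidity}, shows that such a function is close to a single plane wave, uniformly in the dimension. After smoothing it to a function $g$, we prove that the tensor $\nabla g\otimes\nabla g-g\nabla^2g$ is almost constant and that its mean has almost rank one. Distinct dual vectors are at least $\mu$ apart, so only one pair $\pm\xi$ can carry the Fourier mass. The exact first-order equation also governs equality in the Zhong--Yang estimate, which Hang--Wang~\cite{HW} characterize in a fixed dimension.

\subsection{Quantitative stability and competing slabs}

Proposition~\ref{prop:local} shows that each almost shortest slab minimizes, with a quadratic deficit, in an $L^1$ neighbourhood of absolute size. A selection argument in the manner of \cite{CL,AFM} then gives Theorem~\ref{thm:stability}. The form of \eqref{eq:stability}, which adds the excess perimeter of a model to the squared distance from it, is modelled on the two-family estimate in \cite{DLL}. Slabs with $|\xi|>\mu$ must be included because $|\xi|/\mu$ can be arbitrarily close to one.

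\section{Variational reduction and spectral bounds}

Let $n\ge2$. Minimizers exist by the direct method. The profile $I$ is continuous, concave and symmetric about $1/2$; see \cite{BP} and \cite[Proposition 2.3]{MilmanSlabs}. A function $\theta:T\to[0,1]$ is called \emph{uniform} if $|\{\theta<u\}|=u$ for all $u\in[0,1]$.

\subsection{Unions of translates}

\begin{lemma}\label{lem:translates}
Let $F\subset T$ have finite perimeter, and let $b\in\R$ and $\rho>0$. Suppose that
\[
 \Per(F)\le\Per(G)+b|F\setminus G|
 \qquad\text{whenever }G\subset F,\ |F\setminus G|\le\rho .
\]
Then, for every $s>0$, the set $F_s=\{x:|F\cap B_s(x)|>0\}$ satisfies
\[
 \Per(F_s)\le\Per(F)+b(|F_s|-|F|).
\]
\end{lemma}

\begin{proof}
Choose $r>0$ such that $|F\triangle(F+a)|\le\rho$ for $|a|\le r$. Take a dense sequence $a_0=0,a_1,\ldots$ in the open ball $B_s\subset\R^n$, with each $a_k$, $k\ge1$, within distance $r$ of an earlier term. Put
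\[
 U_k=\bigcup_{j\le k}(F+a_j),\qquad G_k=(F+a_k)\cap U_{k-1}.
\]
Then $|(F+a_k)\setminus G_k|=|U_k|-|U_{k-1}|\le\rho$. Submodularity of perimeter \cite[Lemma 12.22]{Maggi} and the hypothesis, translated by $a_k$, give
\[
 \Per(U_k)-\Per(U_{k-1})\le\Per(F+a_k)-\Per(G_k)\le b(|U_k|-|U_{k-1}|).
\]
Summation and lower semicontinuity prove the asserted bound for $U=\bigcup_kU_k$.

It remains to identify $U$. By continuity of translations in $L^1$, we have $|(F+a)\setminus U|=0$ for every $a\in B_s$. Integration in $a$ gives $|F_s\setminus U|=0$. Conversely, $x\in F_s$ whenever some $x-a_j$ is a density point of $F$. Thus $U=F_s$.
\end{proof}

\begin{proposition}\label{prop:coordinate}
Let $|F|=v\in(0,1)$, $\Per(F)=p<\infty$, $h\in\R$ and $\eta\ge0$. Suppose that for each $\eta'>\eta$ the inequality
\begin{equation}\label{eq:almost-min}
 \Per(G)\ge p+h(|G|-v)-\eta'|F\triangle G|
\end{equation}
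holds whenever $|F\triangle G|$ is sufficiently small. Then there is a uniform Lipschitz function $\theta$ such that $F=\{\theta<v\}$ and
\[
 |\nabla\theta|\le p+h(\theta-v)+\eta|\theta-v|\qquad\text{almost everywhere}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:almost-min}, $\Per(F)\le\Per(G)+C|F\triangle G|$ whenever $F\triangle G$ lies in a small ball. For such sets, both $F$ and its complement have positive lower density at every point of the support of $D\chi_F$ \cite[Theorem 21.11]{Maggi}. This support is therefore null. We may take $F$ open, with this support as the common boundary of $F$ and $T\setminus\overline F$.

Let $d$ be the signed distance to $\partial F$, negative in $F$, and put $U(s)=|\{d<s\}|$. Since $|\nabla d|=1$ almost everywhere, the coarea formula shows that $U$ is absolutely continuous, with $U'(s)=\Per(\{d<s\})$ for almost every $s$.

Apply Lemma~\ref{lem:translates} to $F$ with $b=h+\eta'$ and to its complement with $b=-h+\eta'$. Letting $\eta'\downarrow\eta$ gives
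\[
 U'\le p+h(U-v)+\eta|U-v|\qquad\text{almost everywhere}.
\]
The function $\theta=U\circ d$ is uniform and Lipschitz, and $\{\theta<v\}=F$. The law of $d$ is absolutely continuous, so $|\nabla\theta|=U'\circ d$ almost everywhere.
\end{proof}

If $I$ is differentiable at $v$, every minimizer of volume $v$ satisfies the hypothesis with
\begin{equation}\label{eq:minimizer-data}
 p=I(v),\qquad h=I'(v),\qquad\eta=0,
\end{equation}
because $\Per(G)\ge I(|G|)$. Moreover $h\ge0$ when $v\le1/2$.

\subsection{The profile and the first eigenvalue}

Fix $v=1/2-\delta\in(0,1/2]$, $0<p\le\mu/\pi$ and $h\ge0$. Define
\begin{equation}\label{eq:model}
 L(u)=p+h(u-v),\quad
 t(u)=\int_v^u\frac{du'}{L(u')},\quad
 D=\int_0^1\frac{du}{L(u)},\quad
 \tau=\frac h{2L(1/2)} .
\end{equation}
When $L\ge0$ on $[0,1]$, we have $0\le\tau\le1$ and
\begin{equation}\label{eq:model-values}
 h=\frac{2\tau p}{1-2\tau\delta},\qquad
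 D=\frac{1-2\tau\delta}{p}\cdot\frac{\artanh\tau}\tau\in(0,\infty].
\end{equation}
Expressions at $\tau=0$ or $h=0$ are understood as limits.

\begin{lemma}\label{lem:spectral}
Let $\theta$ be uniform and Lipschitz, with $|\nabla\theta|\le L(\theta)$. Then
\begin{equation}\label{eq:spectral}
 \mu^2\le\lambda:=\frac{\pi^2}{D^2}+\frac{h^2}4,\qquad
 \Bigl(1-\frac{36}5\delta^2\Bigr)\lambda\le\pi^2p^2,\qquad
 \tau\le\frac{36}5\delta .
\end{equation}
If $D<\infty$ and $|\nabla\theta|\le w(t(\theta))L(\theta)$ for a bounded function $w\ge0$, then
\begin{equation}\label{eq:weighted}
 \mu^2\le\lambda\cdot\frac2D\int_{t(0)}^{t(1)}w(t)^2\sin^2\frac{\pi(t-t(0))}D\,dt .
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis forces $L\ge0$ on $[0,1]$. Assume first that $D<\infty$. In the variable $t$ we have $L=pe^{ht}$ and $du=pe^{ht}dt$. Put
\[
 \psi=e^{-ht/2}\sin\frac{\pi(t-t(0))}D,\qquad
 \varphi=-\frac{\psi'+h\psi}\lambda .
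\]
Then $\varphi'=\psi$ and $\lambda\varphi e^{ht}=-(\psi e^{ht})'$. Since $\psi$ vanishes at both endpoints, $\int\varphi\,du=0$ and $\lambda\int\varphi^2du=\int\psi^2du$.

The function $\varphi(t(\theta))$ therefore has mean zero on $T$. Its Dirichlet energy is at most $\int w^2\psi^2du$, so the Poincar\'e inequality gives \eqref{eq:weighted}. Taking $w=1$ gives $\mu^2\le\lambda$. If $D=\infty$, apply this argument to $L+\epsilon$ and let $\epsilon\downarrow0$.

For $j\ge2$, the coefficient of $\tau^{2j}$ in $\artanh^2\tau$ is
\[
 \frac1j\sum_{i=1}^j\frac1{2i-1}\ge\frac4{3j}\ge\Bigl(\frac23\Bigr)^{j-1}.
\]
Hence $\tau^2/\artanh^2\tau\le1-2\tau^2/3$. Since $2/3-1/\pi^2>5/9$, equation \eqref{eq:model-values} yields
\begin{equation}\label{eq:tilt}
 (1-2\tau\delta)^2\lambda\le\pi^2p^2\Bigl(1-\frac59\tau^2\Bigr).
\end{equation}
The inequality $(1-xy)^2\ge(1-x^2)(1-y^2)$, with $x=\sqrt5\,\tau/3$ and $y=6\delta/\sqrt5$, gives the second assertion of \eqref{eq:spectral}. Finally $\lambda\ge\mu^2\ge\pi^2p^2$, so \eqref{eq:tilt} implies $1-4\tau\delta\le1-5\tau^2/9$. This is the third assertion.
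\end{proof}

\begin{lemma}\label{lem:small}
Put $u_*=10^{-5}$. Every flat torus of dimension at least one satisfies
\[
 I(v)\ge\frac74\,\mu\min\{v,1-v,u_*\}\qquad(0\le v\le1).
\]
\end{lemma}

\begin{proof}
On a circle $I=\mu/\pi$ on $(0,1)$, so let $n\ge2$. By continuity, concavity and symmetry, it suffices to treat points $v\le u_*$ at which $I$ is differentiable.

Apply Proposition~\ref{prop:coordinate} with \eqref{eq:minimizer-data}, and write $p=rv$. Then $0\le h\le r$, because $L(0)\ge0$. Since $h\mapsto h^{-1}\log(1+h/p)$ decreases,
\[
 D=\frac1h\log\Bigl(1+\frac h{p-hv}\Bigr)\ge\frac1h\log\Bigl(1+\frac hp\Bigr)
 \ge\frac1r\log\Bigl(1+\frac1v\Bigr)>\frac{11.5}r .
\]
By \eqref{eq:spectral}, $\mu^2\le r^2(\pi^2/11.5^2+1/4)<0.325\,r^2<(4r/7)^2$.
\end{proof}

\section{Tensor identities and concentration on one frequency}

\begin{proposition}\label{prop:rigidity}
For every $\sigma>0$ there is $\epsilon>0$, depending only on $\sigma$, with the following property. Let $T$ be a flat torus with $\mu=1$, and let $\theta$ be a uniform Lipschitz function with $\pi|\nabla\theta|\le1+\epsilon$. Then there is a primitive $\xi\in\Lambda^*$ with $|\xi|\le1.01$ such that
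\[
 \alpha_\xi(\{\theta<v\})\le\sigma\qquad(0<v<1).
\]
\end{proposition}

\begin{proof}
Consider any sequence of tori and functions satisfying the hypotheses with $\epsilon\to0$. The dimensions may be unbounded. It suffices to prove the conclusion for all late terms. We omit the index of the sequence. All tensor norms are Hilbert--Schmidt norms, and the constants $C,C_k$ do not depend on the torus.

\smallskip\noindent\emph{Step 1: an approximate eigenfunction.}
The function $f=\cos\pi\theta$ satisfies
\[
 \int f=0,\qquad\int f^2=\frac12,\qquad|\nabla f|^2\le(1+\epsilon)^2(1-f^2).
\]
Together with the Poincar\'e inequality, this gives $1/2\le\int|\nabla f|^2\le(1+\epsilon)^2/2$. Hence
\begin{equation}\label{eq:shell}
 \sum_{\xi\ne0}(|\xi|^2-1)|\widehat f(\xi)|^2\longrightarrow0,
\end{equation}
where every term is nonnegative. The nonnegative bounded function $(1+\epsilon)^2(1-f^2)-|\nabla f|^2$ has integral tending to zero. Therefore
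\begin{equation}\label{eq:eikonal}
 \bigl\||\nabla f|^2+f^2-1\bigr\|_2\longrightarrow0 .
\end{equation}

\smallskip\noindent\emph{Step 2: smoothing.}
Let $Z$ be a standard Gaussian vector in $\R^n$, and put
\[
 g(x)=e\cdot\E f(x+\sqrt2Z),\qquad\text{so that}\qquad
 \widehat g(\xi)=e^{1-|\xi|^2}\widehat f(\xi).
\]
Parseval's identity for the Hermite expansion of $Z\mapsto f(x+\sqrt2Z)$ reads
\[
 \sum_{k\ge0}\frac{2^k}{k!}|\nabla^kg(x)|^2=e^2\,\E f(x+\sqrt2Z)^2\le e^2 .
\]
Thus $|\nabla^kg|\le C_k$ everywhere. For $y\ge1$ we have
\[
 (1+y)(1-e^{1-y})^2\le C(y-1),\qquad y^k(y-1)^2e^{2-2y}\le C_k(y-1).
\]
Taking $y=|\xi|^2$ and using \eqref{eq:shell}, we obtain
\begin{equation}\label{eq:smoothing}
 \|g-f\|_{H^1}\to0,\qquad\|\nabla^k(\Delta g+g)\|_2\to0\quad(k\ge0).
\end{equation}

For tensor fields, write $X\approx Y$ if $\|\nabla^k(X-Y)\|_2\to0$ for every $k\ge0$. This relation is preserved by $\nabla$, and also by $\Delta$, since $\|\Delta X\|_2=\|\nabla^2X\|_2$ on a flat torus. It is preserved by multiplication with, or contraction against, any field whose derivatives of each order $k\ge0$ are uniformly bounded. Indeed, a contraction between two different factors has norm at most the product of their norms. No pointwise bound on a trace, which would depend on $n$, is used below.

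By \eqref{eq:eikonal} and \eqref{eq:smoothing}, the function $R=|\nabla g|^2+g^2-1$ tends to zero in $L^2$. Its derivatives of each order are uniformly bounded, and Fourier expansion gives $\|\nabla^kR\|_2^2\le\|R\|_2\|\nabla^{2k}R\|_2$. Consequently
\begin{equation}\label{eq:two-equations}
 \Delta g\approx-g,\qquad|\nabla g|^2+g^2\approx1 .
\end{equation}

\smallskip\noindent\emph{Step 3: an almost parallel tensor.}
Write $q=\nabla g$, $A=\nabla^2g$ and $W=\nabla^3g$. We have the identities
\begin{align*}
 \tfrac12\nabla R&=Aq+gq,\\
 \tfrac12\Delta R&=|A|^2+q\cdot\nabla\Delta g+|q|^2+g\Delta g,\\
 \tfrac12\Delta(|A|^2-g^2)&=|W|^2+\langle A,\nabla^2\Delta g\rangle-|q|^2-g\Delta g .
\end{align*}
By \eqref{eq:two-equations} they give, in this order,
\begin{equation}\label{eq:three-relations}
 Aq\approx-gq,\qquad|A|^2\approx g^2,\qquad|W|^2\approx|q|^2 .
\end{equation}

Define $\Pi=q\otimes q-gA$. Then
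\[
 |\Pi|^2=|q|^4-2g\,Aq\cdot q+g^2|A|^2\approx(|q|^2+g^2)^2\approx1 .
\]
Its derivative is
\[
 \partial_k\Pi_{ij}=A_{ik}q_j+A_{jk}q_i-A_{ij}q_k-gW_{ijk}.
\]
Each of the tensors $A_{ik}q_j$, $A_{jk}q_i$ and $A_{ij}q_k$ has squared norm $|A|^2|q|^2$. Any two of them have inner product $|Aq|^2$, and each has inner product $\frac12q\cdot\nabla|A|^2$ with $W$. By \eqref{eq:three-relations},
\begin{align*}
 |\nabla\Pi|^2&=3|A|^2|q|^2-2|Aq|^2-g\,q\cdot\nabla|A|^2+g^2|W|^2\\
 &\approx(3-2-2+1)\,g^2|q|^2=0 .
\end{align*}
Let $M=\int\Pi$. The Poincar\'e inequality, applied to each entry, gives $\int|\Pi-M|^2\le\int|\nabla\Pi|^2\to0$. Hence
\begin{equation}\label{eq:mean-tensor}
 |M|^2=\int|\Pi|^2-\int|\Pi-M|^2\longrightarrow1 .
\end{equation}

\smallskip\noindent\emph{Step 4: separation of dual vectors.}
Put $\omega(\xi)=2|\widehat g(\xi)|^2$. Integration by parts gives
\[
 M=2\int q\otimes q=\sum_\xi\omega(\xi)\,\xi\otimes\xi .
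\]
By Step~1 and \eqref{eq:smoothing}, $\omega(0)=0$, $\sum\omega\to1$ and $\tr M=\sum\omega(\xi)|\xi|^2\to1$. Since $\mu=1$, the set $\Xi=\{\xi\in\Lambda^*:1\le|\xi|\le1.01\}$ has $\omega$-mass tending to one. Its elements are primitive. By \eqref{eq:mean-tensor},
\begin{equation}\label{eq:wedge}
 \sum_{\xi,\zeta}\omega(\xi)\omega(\zeta)\bigl(|\xi|^2|\zeta|^2-(\xi\cdot\zeta)^2\bigr)
 =(\tr M)^2-|M|^2\longrightarrow0 ,
\end{equation}
and all terms in this sum are nonnegative.

If $\xi,\zeta\in\Xi$ and $\zeta\ne\pm\xi$, then $|\xi\pm\zeta|\ge1$. Thus $2|\xi\cdot\zeta|\le|\xi|^2+|\zeta|^2-1<1.05$, and the bracket in \eqref{eq:wedge} exceeds $1/2$. It follows that
\[
 \sum_{\xi\in\Xi}\omega(\xi)\bigl(\omega(\xi)+\omega(-\xi)\bigr)\longrightarrow1 .
\]
Some pair $\pm\xi\in\Xi$ therefore has mass tending to one. For a suitable phase $\phi$, the function $f_0(x)=\cos(\xi\cdot x-\phi)$ satisfies $\|f-f_0\|_2\to0$.

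Now $\{\theta<v\}=\{f>\cos\pi v\}$, while $\{f_0>\cos\pi v\}$ is a $\xi$-slab of volume $v$. For every $\beta>0$, their symmetric difference has volume at most
\[
 |\{|f-\cos\pi v|\le\beta\}|+|\{|f-f_0|>\beta\}|
 \le C\sqrt\beta+\beta^{-2}\|f-f_0\|_2^2 ,
\]
because $\theta$ is uniform. This bound is independent of $v$. Choosing $\beta$ small completes the proof.
\end{proof}

\section{Slicing near a slab}

Adjusting the width of a slab shows that
\begin{equation}\label{eq:alpha-lipschitz}
 |\alpha_\xi(E)-\alpha_\xi(F)|\le2|E\triangle F| .
\end{equation}

\begin{proposition}\label{prop:local}
There is an absolute constant $c_1>0$ with the following property. Let $n\ge2$ and $\mu=1$, and let $\xi$ be primitive with $|\xi|\le1.01$. If $0.45<|E|<0.55$ and $\alpha_\xi(E)<10^{-7}$, then
\[
 \Per(E)\ge\frac{|\xi|}\pi+c_1\alpha_\xi(E)^2 .
\]
\end{proposition}

\begin{proof}
The fibres of $z=\xi\cdot x$ are translates of a flat torus whose dual lattice is the orthogonal projection of $\Lambda^*$ to $\xi^\perp$. A vector of $\Lambda^*\setminus\Z\xi$ can be changed by a multiple of $\xi$ so that its component along $\xi$ has length at most $|\xi|/2$. Its projection thus has length at least $(1-|\xi|^2/4)^{1/2}>6/7$. By Lemma~\ref{lem:small}, the profile of a fibre is at least
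\[
 J(u)=\tfrac32\min\{u,1-u,u_*\}.
\]

We may assume that $E$ has finite perimeter. Approximate $\chi_E$ by piecewise affine functions whose gradients are nowhere parallel to $\xi$, and take level sets. By \eqref{eq:alpha-lipschitz}, this reduces the proof to polyhedral sets with no facet orthogonal to $\xi$.

Let $u(z)$ be the volume fraction of $E$ in the fibre over $z\in\R/2\pi\Z$. This function is Lipschitz. The coarea formula and Minkowski's inequality give the standard slicing estimate \cite{BCF,MilmanSlabs}
\begin{equation}\label{eq:slicing}
 2\pi\Per(E)\ge\int_0^{2\pi}\sqrt{|\xi|^2u'^2+J(u)^2}\,dz .
\end{equation}
Since $\alpha_\xi(E)<10^{-7}=u_*/100$, each of the sets $\{u\le u_*\}$ and $\{u\ge1-u_*\}$ has length at least $2\pi\cdot0.44>2.76$. In particular, $a=\min u$ and $b=1-\max u$ are at most $u_*$.

Define $\gamma:[a,1-b]\to[0,1]$ by $\gamma(u)=a/u$ for $u\le u_*$, by $\gamma(u)=b/(1-u)$ for $u\ge1-u_*$, and by zero otherwise, with $0/0=0$. The integrand in \eqref{eq:slicing} is at least
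\[
 |\xi|\sqrt{1-\gamma(u)^2}\,|u'|+\gamma(u)J(u).
\]
Every value in $(a,1-b)$ is attained at least twice, and $\int_1^\infty(1-\sqrt{1-x^{-2}})\,dx=\pi/2-1$. Therefore
\[
 \int\sqrt{1-\gamma(u)^2}\,|u'|\,dz\ge2-\pi(a+b),\qquad
 \int\gamma(u)J(u)\,dz\ge4.14\,(a+b).
\]
Put $\mathcal D=2\pi\Per(E)-2|\xi|$. Since $\pi|\xi|<3.18$, we conclude that
\begin{equation}\label{eq:linear-gain}
 \mathcal D\ge0.9\,(a+b)\ge0 .
\end{equation}

As $\alpha_\xi\le1$, we may assume $\mathcal D\le1/2$. Minkowski's inequality in \eqref{eq:slicing} gives
\[
 |\xi|^2\Bigl(\int|u'|\Bigr)^2+\Bigl(\int J(u)\Bigr)^2\le(2|\xi|+\mathcal D)^2 .
\]
We also have $\int|u'|\ge2(1-a-b)$ and $J(u)\ge3u_*\min\{u,1-u\}$. By \eqref{eq:linear-gain},
\begin{equation}\label{eq:two-bounds}
 \int\min\{u,1-u\}\,dz\le C\sqrt{\mathcal D},\qquad\int|u'|\,dz\le\frac52,
\end{equation}
with an absolute constant $C$.

If almost every level in $(1/4,3/4)$ were crossed at least four times, then $\int|u'|\ge3-2(a+b)>5/2$. Hence $\{u>\ell\}$ is a single arc for some $\ell\in(1/4,3/4)$. The corresponding slab $S$ satisfies
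\[
 2\pi|E\triangle S|=\int|u-\chi_{\{u>\ell\}}|\,dz\le3\int\min\{u,1-u\}\,dz .
\]
Since $\alpha_\xi(E)\le2|E\triangle S|$, the result follows from \eqref{eq:two-bounds}.
\end{proof}

\section{The sharp profile, stability and all equality cases}

Rescale so that $\mu=1$. Let $\epsilon$ be given by Proposition~\ref{prop:rigidity} for $\sigma=10^{-8}$, and put
\[
 \varepsilon_1=\min\{1/50,\epsilon/15\},\qquad\varepsilon_0=\varepsilon_1/2 .
\]

\subsection{The profile near half volume}

\begin{lemma}\label{lem:plateau}
If $|v-1/2|\le\varepsilon_1$, then $I(v)=1/\pi$.
\end{lemma}

\begin{proof}
By continuity and symmetry, it suffices to treat points $v=1/2-\delta$, $0\le\delta\le\varepsilon_1$, at which $I$ is differentiable. Let $F$ be a minimizer, and take $\theta$ from Proposition~\ref{prop:coordinate} with the data \eqref{eq:minimizer-data}. By \eqref{eq:model-values} and \eqref{eq:spectral}, $h\le15\delta p$. Since $p\le1/\pi$,
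\[
 \pi|\nabla\theta|\le1+15\delta\le1+\epsilon .
\]
Proposition~\ref{prop:rigidity} gives a primitive $\xi$ with $|\xi|\le1.01$ and $\alpha_\xi(F)\le10^{-8}$. Proposition~\ref{prop:local} then gives $I(v)=\Per(F)\ge|\xi|/\pi\ge1/\pi$.
\end{proof}

\subsection{Global stability and classification}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Put $\eta=\min\{10^{-8},\varepsilon_1/4\}$. If $\Per(E)-1/\pi\ge\eta^2$, then \eqref{eq:stability} holds with any shortest $\xi$, provided $c_0\le\eta^2$.

Otherwise let $F$ minimize
\[
 \Phi(G)=\Per(G)-I(|G|)+\eta|G\triangle E|
\]
among all subsets of $T$. The direct method applies because $I$ is bounded and continuous. By Lemma~\ref{lem:plateau}, $\Phi(F)\le\Phi(E)<\eta^2$. Since $\Per(F)\ge I(|F|)$, this gives
\[
 |F\triangle E|\le\eta,\qquad\Per(F)\le1/\pi+\eta^2 .
\]
In particular $\bigl||F|-1/2\bigr|<\varepsilon_1$, so $I$ is constant near $|F|$. The inequality $\Phi(G)\ge\Phi(F)$ now yields $\Per(G)\ge\Per(F)-\eta|F\triangle G|$ whenever $|F\triangle G|$ is small.

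Proposition~\ref{prop:coordinate}, with $h=0$, represents $F$ as a sublevel set of a uniform function satisfying
\[
 \pi|\nabla\theta|\le1+\pi(\eta^2+\eta)\le1+\epsilon .
\]
By Proposition~\ref{prop:rigidity} and \eqref{eq:alpha-lipschitz}, some primitive $\xi$ with $|\xi|\le1.01$ has $\alpha_\xi(E)\le3\cdot10^{-8}$. Proposition~\ref{prop:local} gives
\[
 \Per(E)-\frac1\pi\ge\frac{|\xi|-1}\pi+c_1\alpha_\xi(E)^2 .
\]
This proves \eqref{eq:stability} with $c_0=\min\{\eta^2,c_1,1/\pi\}$.

To see that the exponent is optimal, take a shortest slab. Replace one of its two boundary tori by the normal graph of $s\psi$, where $\psi$ is smooth, nonzero and of mean zero. The volume is unchanged and the deficit is $O(s^2)$. The distance to slabs of the same direction is comparable to $|s|$, and the distance to slabs of every other direction is bounded below.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
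The value of the profile is given by Lemma~\ref{lem:plateau}, and shortest slabs attain it. If $E$ is any minimizer, \eqref{eq:stability} gives a vector $\xi$ with $|\xi|=\mu$ and $\alpha_\xi(E)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
By concavity $I(v)/v$ is nonincreasing, which gives (1). Every path in (2) contains a set of volume $1/2$, and a path of shortest slabs attains $\mu/\pi$.

For (3), choose $s$ so that the parallel set of $E$ at signed distance $s$ has volume $1/2$. Its boundary is covered by points $x+s\nu(x)$, $x\in\partial E$, at which all factors of the Jacobian $\prod_j(1+s\kappa_j)$ are nonnegative. Since $\sum_j\kappa_j=0$, this Jacobian is at most one. Hence $\Per(E)\ge I(1/2)=\mu/\pi$.

In the case of equality, either $s=0$ or all principal curvatures vanish. If $s=0$, Theorem~\ref{thm:main} applies to $E$. Otherwise $E$ is a union of parallel slabs, and the value of its perimeter leaves only one shortest slab.
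\end{proof}

\section{An explicit interval in dimension three}

In this section $n=3$, and $E$ is a minimizer of volume $v=1/2-\delta$ with $0\le\delta\le1/20$. Its boundary $\Sigma$ is smooth and has constant mean curvature. Write its principal curvatures as $H\pm\kappa$ with $\kappa\ge0$, and put $h=2H$. The number $h$ lies between the one-sided derivatives of $I$ at $v$. Thus $h\ge0$, after taking the complement if necessary when $\delta=0$.

Let $\E$ denote the average over $\Sigma$. Volume-constrained stability states that
\begin{equation}\label{eq:second-variation}
 \E|\nabla\psi|^2\ge2\,\E[(\kappa^2+H^2)\psi^2]\qquad\text{whenever }\E\psi=0 .
\end{equation}
Testing with locally constant functions shows that $\Sigma$ is connected unless it is totally geodesic.

\subsection{A moment bound for the curvature}

The next estimate combines stability with the equation for the second fundamental form, following the method of Schoen--Simon--Yau~\cite{SSY}.

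\begin{lemma}\label{lem:moments}
One has $\E\kappa^4\le(3+\sqrt5)(\E\kappa^2)^2$.
\end{lemma}

\begin{proof}
We may assume $\kappa\not\equiv0$ and, by scaling, $\E\kappa^2=1$. The Hopf differential is holomorphic, so the zeros of $\kappa$ are isolated, and away from them $\Delta\log\kappa=2(H^2-\kappa^2)$. Multiply by $\kappa^2$ and integrate by parts. The boundary terms at the zeros vanish, and
\[
 \E|\nabla\kappa|^2=\E[\kappa^2(\kappa^2-H^2)]\le\E\kappa^4 .
\]
Write $m_j=\E\kappa^j$. Taking $\psi=\kappa-m_1$ in \eqref{eq:second-variation} gives $m_4\le4m_1m_3-2m_1^2$.

Put $m_1=\cos\phi$ with $0\le\phi\le\pi/2$, and $y=m_4-1\ge0$. Cauchy--Schwarz for the covariance of $\kappa$ and $\kappa^2$ gives $m_3-m_1\le\sqrt y\sin\phi$. Hence
\[
 y\le\cos2\phi+2\sqrt y\sin2\phi\le\sqrt{1+4y},
\]
and so $y\le2+\sqrt5$.
\end{proof}

\subsection{Exclusion of curved minimizers}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
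By complementation it suffices to treat $v\le1/2$. If $\Sigma$ is totally geodesic, then $E$ is a union of parallel slabs, and $\Per(E)\le\mu/\pi$ leaves only one shortest slab. Suppose that $\Sigma$ is not totally geodesic.

Rescale so that $p=\Per(E)=1$. Then $\mu\ge\pi$, and the Euclidean area of $\Sigma$ equals the covolume $V$ of $\Lambda$. Gauss's bound for the shortest vector of a three-dimensional lattice \cite{CS} gives $\mu^3\le\sqrt2\,(2\pi)^3/V$. Hence $V\le8\sqrt2$.

A nonplanar stable surface of genus at most one in a flat three-torus is a round sphere or a round tube about a closed geodesic \cite{RR}. A sphere would give $V=36\pi v^2>8\sqrt2$. A tube projects along its axis to a disk in a flat two-torus. If that torus has area $a$, it has a closed geodesic of squared length at most $2a/\sqrt3$. Comparing the disk with a strip gives $v\le2/(\sqrt3\,\pi)<9/20$. Thus $\Sigma$ has genus at least two, and Gauss--Bonnet gives\begin{equation}\label{eq:total-curvature}
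 \E\kappa^2\ge4\pi/V>1.11 .
\end{equation}

Let $d$, $U$ and $\theta=U\circ d$ be as in the proof of Proposition~\ref{prop:coordinate}, and let $L,t,D,\tau$ be given by \eqref{eq:model}. Let $\Sigma_s\subset\Sigma$ consist of the points whose normal segment realizes the distance to $\Sigma$ up to signed length $s$. These sets decrease as $|s|$ increases on either side of zero. For almost every $s$ in the range of $d$, the area formula gives
\[
 m(s):=U'(s)=(1+sH)^2\,\E\bigl[(1-y^2\kappa^2)\chi_{\Sigma_s}\bigr],
 \qquad y=\frac s{1+sH}.
\]
Here $1+sH>0$, and $y^2\kappa^2\le1$ on $\Sigma_s$. It follows that $\omega(s)=e^{-hs}m(s)$ is nonincreasing in $|s|$ on either side of zero, and
\[
 \omega(s)\le\E(1-y^2\kappa^2)_+\le1 .
\]
Use $(1-r)_+\le(1-r/2)^2$, Lemma~\ref{lem:moments} and \eqref{eq:total-curvature}. Since $3+\sqrt5<16/3$, we obtain
\begin{equation}\label{eq:density-gain}
 \omega(s)\le1-x+\tfrac43x^2\qquad\text{for every }x\in[0,1.11\,y^2].
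\end{equation}

Evaluate $L$ and $t$ at $u=U(s)$. Then $L=e^{ht}$ and
\[
 \int_0^te^{hr}dr=u-v=\int_0^se^{hr}\omega(r)\,dr .
\]
Thus $s$ and $t$ have the same sign, and $|s|\ge|t|$. For $s<0$ this gives $m\le\omega L$. For $s>0$, monotonicity of $\omega$ gives $L-1\ge\omega(e^{hs}-1)=m-\omega$. In both cases
\begin{equation}\label{eq:volume-gain}
 \frac mL\le1-\frac{1-\omega}{\max\{L,1\}} .
\end{equation}

In particular $|\nabla\theta|=m\circ d\le L(\theta)$, so Lemma~\ref{lem:spectral} applies. With \eqref{eq:model-values} it yields
\[
 \tau\le0.36,\qquad h\le15\delta\le\tfrac34,\qquad D\ge0.964,\qquad
 \lambda\le\frac{\pi^2}{0.982}.
\]
Hence $L\le1.4125$ and $t\le1-v\le0.55$. Also $hv\le15\delta(1/2-\delta)\le0.3375$, and therefore
\[
 -t\le v\,\frac{-\log(1-hv)}{hv}\le0.61 .
\]
Since $H\le3/8$, we have $|y|\ge|t|/1.207$ on both sides of $\Sigma$. We may therefore take $x=0.76\,t^2\le0.283$ in \eqref{eq:density-gain}, which gives $1-\omega\ge0.473\,t^2$. By \eqref{eq:volume-gain},
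\[
 \frac mL\le w(t):=1-\frac{t^2}3,\qquad w(t)^2\le1-\frac58t^2 .
\]

The probability density $\frac2D\sin^2(\pi(t-t(0))/D)$ on $[t(0),t(1)]$ has variance
\[
 D^2\Bigl(\frac1{12}-\frac1{2\pi^2}\Bigr)>0.0303 .
\]
Its second moment is at least as large. Inequality \eqref{eq:weighted} now gives
\[
 \pi^2\le\mu^2\le\frac{1-\frac58\cdot0.0303}{0.982}\,\pi^2<\pi^2 ,
\]
a contradiction.
\end{proof}

\end{document}
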